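\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\hc}{h^{\mathrm c}}
\newcommand{\sg}{\varsigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\mathbf v}
\newcommand{\uu}{\mathbf u}
\newcommand{\cc}{\mathbf c}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\allowdisplaybreaks

\begin{document}

\title{Traces of Commutators in the Modular Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

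\begin{abstract}
We prove that a positive proportion of the integers are traces of commutators in $\SL_2(\ZZ)$, and likewise in every congruence subgroup. We also find the average order of magnitude in Sarnak's problem of counting the integral points on the surface $x^2+y^2+z^2-xyz-2=t$ that come from commutators. The number of orbits of such points has order $(\log|t|)^{3/2}$ on average. It is at most $(\log|t|)^{2-\log2+o(1)}$ for almost all $t$, with equality for a positive proportion of $t$. The proofs combine Hilbert reciprocity with a variance estimate in arithmetic progressions of large modulus, and build on the works of Ghosh--Sarnak and Mishra on the integral Hasse principle for these surfaces.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a group, and write $[A,B]=ABA^{-1}B^{-1}$ for the commutator of $A,B\in G$. When $G$ is a free group or a free product, Wicks~\cite{wicks} described the commutators as cyclic words. Park~\cite{park} used this description to count their conjugacy classes by word length in a family of groups that includes $\operatorname{PSL}_2(\ZZ)\cong\ZZ/2\ZZ*\ZZ/3\ZZ$.

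For $G=\SL_2(\ZZ)$, the arithmetic measure of a conjugacy class is its trace. The traces of commutators are governed by Fricke's identity
\[
\Tr[A,B]=M(\Tr A,\Tr B,\Tr AB),\qquad M(x,y,z):=x^2+y^2+z^2-xyz-2 .
\]
A commutator of trace $t$ therefore produces an integral point on the Markoff-type surface $M_t$ with equation $M(x,y,z)=t$. The converse fails, and this paper measures how often it holds.

\subsection{Motivation and main results}

\begin{definition}
A \emph{commutator point} is a triple $(\Tr A,\Tr B,\Tr AB)$ with $A,B\in\SL_2(\ZZ)$.
\end{definition}

The motivation for~\cite{park} was a question of Sarnak, recorded in~\cite[\S1.3]{park}, which asks for the asymptotic number of commutator points on $M_t$ as $|t|\to\infty$. These points must be counted up to symmetry. The \emph{Markoff group} is generated by the permutations of the coordinates, the changes of two signs, and the Vieta involutions such as $(x,y,z)\mapsto(x,y,xy-z)$. It preserves $M_t(\ZZ)$. It also preserves the set of commutator points, since its generators are induced by Nielsen moves and sign changes of $(A,B)$. For $t\ne2$, let $h(t)$ be the number of orbits in $M_t(\ZZ)$, which is finite, and let $\hc(t)$ be the number of orbits of commutator points.

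The first issue is whether $\hc(t)$ is nonzero, that is, whether $t$ is the trace of a commutator. We treat this for every principal congruence subgroup $\Gamma(N)$, including $\Gamma(1)=\SL_2(\ZZ)$. Call $t\in\ZZ$ \emph{$N$-admissible} if for each prime $p$ it equals $\Tr[A,B]$ for some $A,B\in\SL_2(\ZZ_p)$ congruent to $I$ modulo $N$. We will see that the $N$-admissible integers have a natural density $\alpha_N>0$.

\begin{theorem}\label{thm1}
Let $N\ge1$. Apart from a set of density zero, every $N$-admissible integer $t$ such that $t-2$ has a prime factor greater than $|t|^{4/5}$ is the trace of a commutator of two elements of $\Gamma(N)$. Consequently, the traces of such commutators have lower density at least $\alpha_N\log(5/4)>0$.
\end{theorem}

Thus more than $22\%$ of the admissible integers occur. To our knowledge, a positive proportion was not known for any $N$. For $N=2$, Ogrodnik~\cite[\S1]{ogrodnik} points out that it was unknown even for the traces of the whole commutator subgroup of $\Gamma(2)$, and raises the possibility that single commutators suffice. Theorem~\ref{thm1} confirms this.

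Our second theorem concerns Sarnak's question itself. Let $\omega(n)$ be the number of distinct prime factors of $n$.

\begin{theorem}\label{thm2}
\ 
\begin{enumerate}
\item For large $X$,
\[
\sum_{3\le|t|\le X}\hc(t)\asymp X(\log X)^{3/2}.
\]
\item For every $\eps>0$, there are a constant $c_\eps>0$ and a set of upper density at most $\eps$ outside of which the following bounds hold. For all $t$,
\[
\hc(t)\le c_\eps^{-1}\,\frac{(\log|t|)^2}{2^{\omega(t-2)}}.
\]
For all $1$-admissible $t$ such that $t-2$ has a prime factor greater than $|t|^{4/5}$,
\[
\hc(t)\ge c_\eps\,\frac{(\log|t|)^2}{2^{\omega(t-2)}}.
\]
\end{enumerate}
\end{theorem}

The average order of $h(t)$ is $(\log|t|)^2$ by the reduction theory of Ghosh and Sarnak~\cite[\S1]{gs}. Part (1) therefore says that the proportion of orbits coming from commutators has order $(\log X)^{-1/2}$. Since $\omega(t-2)\sim\log\log|t|$ for almost all $t$, part (2) gives
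\[
\hc(t)=(\log|t|)^{2-\log2+o(1)}
\]
for almost all of the integers in Theorem~\ref{thm1} with $N=1$. This is smaller than the average, as $2-\log2=1.306\ldots$.

Theorem~\ref{thm2} gives orders of magnitude. We do not obtain an asymptotic formula with a leading constant, nor do we remove the condition on the largest prime factor. Both problems are discussed in Section~\ref{sec:conclusion}.

\subsection{Geometric applications}
A closed geodesic on $\Gamma(N)\backslash\mathbb H$ is the boundary of a mapped one-holed torus exactly when it represents a commutator. (For $N=1$, maps are taken in the orbifold sense.) Its length $\ell$ and trace $t$ satisfy $|t|=2\cosh(\ell/2)$, so Theorem~\ref{thm1} has the following consequence.

\begin{corollary}
For large $\ell$, the closed geodesics on $\Gamma(N)\backslash\mathbb H$ that bound a one-holed torus have $\asymp_Ne^{\ell/2}$ distinct lengths up to $\ell$. In particular, they realize a positive proportion of all lengths of closed geodesics.
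\end{corollary}

Such geodesics are very rare. On a closed hyperbolic surface, Erlandsson and Souto~\cite{es} showed that their number is asymptotic to a constant times $\ell^2e^{\ell/2}$, out of about $e^\ell/\ell$ closed geodesics in all. Chakraborty, Choi, and Nag~\cite{ccn} have recently studied the analogous counts in hyperbolic groups. Counts of this kind are made with multiplicity, and they do not determine how many distinct lengths occur.

\subsection{Connections to number theory}
Ghosh and Sarnak~\cite{gs} proved that $M_t(\ZZ)$ is nonempty for almost all $t$ with no congruence obstruction. Mishra~\cite{mishra}, with an appendix by Wang, reduced the number of exceptions up to $X$ to $O(X(\log X)^{-2+\eps})$. This covers almost all $t$ with $t-2$ prime, where the lifting condition below is essentially vacuous, but such $t$ have density zero. Ghosh, Meiri, and Sarnak~\cite{gms} studied the passage from points on $M_t$ to commutators, and gave an effective procedure for deciding whether a point lifts.

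A point with $x\ne\pm2$ and $t\neq2$ lifts precisely when the quaternion algebra $(x^2-4,\,t-2)_\QQ$ splits. This algebra is standard in the theory of two-generator groups~\cite[\S3.6]{mr}. Theorem~\ref{thm2}(1) is thus a case of Serre's problem~\cite{serre} on the number of conics in a family that have a rational point. Theorems~\ref{thm1} and~\ref{thm2}(2) require such conics on individual surfaces $M_t$, each of which typically carries only about $(\log|t|)^2$ orbits.

Several of our tools come from earlier work. The idea of keeping $x$ small and estimating a variance by Kloosterman's method is from~\cite{gs}, where the diagonal terms are treated using~\cite{bg}. Letting $x$ grow to a small power of $|t|$, and truncating the singular series additively, follows~\cite{mishra}. Using reciprocity to dispose of one last prime is a familiar device in half-dimensional sieve problems~\cite{iwaniec}. The main new ingredient is a variance estimate along the multiples of an integer $d$ as large as $|t|^{1/5-\eta}$, with $x$ restricted to a set depending on $d$.

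\subsection{Strategy of proof}
Suppose that $t-2=d\ell$, where $\ell$ is a large prime. We consider only those $x$ for which $x^2-4$ is a nonzero square modulo each prime dividing $d$. After imposing fixed congruences at the primes dividing $6N$, the algebra of any resulting point splits away from $\ell$. By reciprocity, it splits at $\ell$ too.

For fixed $d$, we then bound the variance of the number of such points as $t-2$ runs over \emph{all} multiples of $d$. The expected number is about $2^{-\omega(d)}(\log|t|)^2$, which typically exceeds $\log|t|$ by a power of $\log|t|$. As a result, the exceptional set is sparser than the primes, and we may specialize the cofactor to be prime. This is carried out in Section~\ref{sec:thm1}. In Section~\ref{sec:thm2}, we add reduction theory and an upper bound sieve to prove Theorem~\ref{thm2}.

\section{Proof of Theorem~\ref{thm1}}\label{sec:thm1}

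Throughout, we write
\[
F=M-2,\qquad n=t-2,\qquad \Delta=x^2-4,\qquad \Delta'=x'^2-4.
\]
We put $e(\alpha)=e^{2\pi i\alpha}$ and $e_q(a)=e(a/q)$. A starred sum runs over reduced residues, a bar on a residue denotes its inverse, and $\tau$ is the divisor function.

We use Weil's bound $\tau(q)(a,b,q)^{1/2}q^{1/2}$ for the Kloosterman sum $\sum^*_{v\bmod q}e_q(av+b\bar v)$, and his bound $3\sqrt p$ for $\sum_{x\bmod p}\leg{\Delta}{p}e_p(g(x))$, where $p$ is odd and $g$ has degree $1$ or $2$ modulo $p$~\cite[Chapter 11]{ik}. We also use Burgess's bound~\cite{burgess}: a nonprincipal character modulo $m$ has sum $O_\epsilon(E^{1/2}m^{3/16+\epsilon})$ over any interval of length $E\geq1$.

\subsection{Recognizing the commutator points}
We begin with the identity
\begin{equation}\label{ident}
4F(x,y,z)=(2z-xy)^2-\Delta(y^2-4).
\end{equation}

\begin{lemma}\label{lift}
Let $\mathcal O$ be $\ZZ$ or $\ZZ_p$, with fraction field $k$. Let $P=(x,y,z)\in\mathcal O^3$ have $\Delta\ne0$ and $n=F(P)\ne0$. Then $P$ is the trace triple of a pair $A,B\in\SL_2(\mathcal O)$ with $A\equiv B\equiv I\pmod N$ if and only if $x\equiv y\equiv z\equiv2\pmod{N^2}$ and the quaternion algebra $(\Delta,n)_k$ is split.
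\end{lemma}

\begin{proof}
Given $A$ and $B$, the congruences follow from the formula $\Tr g=2-\det(g-I)$ for $g\in\SL_2$. The matrices $i=2A-x$ and $j=AB-BA$ anticommute and have squares $\Delta$ and $n$, so the algebra is split.

Conversely, choose such anticommuting matrices $i,j$ over $k$, and put
\[
A=\frac{x+i}2,\qquad B=\frac y2+\frac{(2z-xy)i+2ij}{2\Delta}.
\]
By \eqref{ident}, these have determinant $1$ and trace triple $P$. Let $\alpha=(A-I)/N$ and $\beta=(B-I)/N$. The congruences show that $\alpha$ and $\beta$ have traces and determinants in $\mathcal O$, and that $\Tr\alpha\beta=(z-x-y+2)/N^2\in\mathcal O$. By the Cayley--Hamilton identity and its polarization, the $\mathcal O$-span of $I,\alpha,\beta,\alpha\beta$ is a ring. It therefore preserves a lattice in $k^2$. In a basis of this lattice, $\alpha$ and $\beta$ are integral, as required.
\end{proof}

We say that $P$ \emph{splits at $p$} if $(\Delta,n)_{\QQ_p}$ is split. For $P\in\ZZ^3$ with $|x|\ge3$ and $n\neq0$, we have the following.
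\begin{itemize}
\item[(S1)] $P$ splits at an odd prime $p$ if $\leg\Delta p=1$ or if $p\nmid n$.
\item[(S2)] $P$ does not split at an odd prime $p$ if $\leg\Delta p=-1$ and $p\,\|\,n$.
\item[(S3)] If $P$ splits at every prime other than a given one, then $(\Delta,n)_\QQ$ is split.
\end{itemize}
For (S1), note that if $p\mid\Delta$ and $p\nmid n$, then $n$ is a square in $\QQ_p$ by \eqref{ident}. Statement (S3) is Hilbert reciprocity, since $\Delta>0$.

For odd $p$, the symbol $\leg\Delta p$ equals $1$ on $(p-3)/2$ classes $x\bmod p$ and equals $-1$ on $(p-1)/2$ classes. When it equals $1$, the form $y^2-xyz+z^2$ is equivalent over $\ZZ_p$ to $v_1v_2$. In particular, Lemma~\ref{lift} shows that the primes $p\nmid6N$ impose no condition on admissibility.

Let $\Sigma$ be the set of primes dividing $6N$, and let $\ZZ_\Sigma=\prod_{p\in\Sigma}\ZZ_p$. Admissibility of $t$ means that $t-2$ lies in a certain compact set $\mathcal A\subset\ZZ_\Sigma$.

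\begin{lemma}\label{cell}
Let $n_0\in\mathcal A$ have no component equal to $0$ or $-4$. There are an integer $N_0$ whose set of prime factors is $\Sigma$, a class $x_0\bmod N_0$, and a nonempty union $\mathcal C\subset\ZZ_\Sigma^2$ of classes modulo $N_0$, such that for every $x\equiv x_0\pmod{N_0}$:
\begin{enumerate}
\item if $(y,z)\in\mathcal C$, then $(x,y,z)$ is congruent to $(2,2,2)$ modulo $N^2$ and splits at each $p\in\Sigma$;
\item the map $F(x,\cdot,\cdot)$ sends the uniform measure on $\mathcal C$ to the uniform measure on $n_0+N_0\ZZ_\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work at one prime $p\in\Sigma$. Start from the trace triple of a pair witnessing admissibility. All nearby points of the surface $F=n_0$ with $\Delta\ne0$ satisfy (1). Indeed, if the starting point has $\Delta\neq0$, then the Hilbert symbol is constant near it. If it has $\Delta=0$, then $n_0$ is a square by \eqref{ident}.

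The surface is smooth and geometrically irreducible, so we can choose a nearby point $(x_0,y_0,z_0)$ on it with $\Delta\ne0$ and $2z_0-x_0y_0\ne0$. Let $m$ be the valuation of $2z_0-x_0y_0$, and take $a>m$ large. Impose the congruences $x\equiv x_0$ and $y\equiv y_0$ modulo $p^{a+m}$, and $z\equiv z_0$ modulo $p^a$. Then (1) holds. For fixed $x$ and $y$, the map
\[
s\mapsto p^{-a-m}\bigl(F(x,y,z_0+p^as)-n_0\bigr)
\]
is an isometry of $\ZZ_p$ onto itself. This gives (2), with $p^{a+m}\,\|\,N_0$.
\end{proof}

We call $(n_0,N_0,x_0,\mathcal C)$ a \emph{cell}, and $n_0+N_0\ZZ_\Sigma$ its \emph{ball}. By Lemma~\ref{lift}, the ball lies in $\mathcal A$. Since $\mathcal A$ is compact and the balls cover it up to a null set, the admissible integers have density $\alpha_N$ equal to the measure of $\mathcal A$. Moreover, finitely many balls contain $t-2$ for all admissible $t$ outside a set of arbitrarily small density. The pair $\left(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\right),\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$ shows that $N^4\in\mathcal A$, so $\alpha_N>0$.

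\subsection{The quadratic characters of $x^2-4$ are equidistributed for most moduli}
For odd squarefree $d$, let $\chi_d^-(x)$ be the indicator of the condition that $\leg\Delta p=1$ for all $p\mid d$. Let $\chi_d^+(x)$ be the indicator of the condition that $\leg\Delta p\ne-1$ for all $p\mid d$. Let $X$ be large, and put $U_0=\exp(\sqrt{\log X})$.

\begin{lemma}\label{chars}
There is a set $\mathcal E$ of positive integers, with $\sum_{k\in\mathcal E}1/k\ll U_0^{-1/30}$, that has the following property. Let $d\le X$ be odd and squarefree, with no divisor in $\mathcal E$. Let $U\in[U_0,X]$ be a power of $2$, and let $r\le U^{1/200}$ be coprime to $d$. Then, for all $a$,
\[
\sum_{\substack{U\le x<2U\\x\equiv a\ (r)}}\frac{\chi_d^\pm(x)}x=\frac{\log2}r\prod_{p\mid d}\frac{p-1\pm2}{2p}+O\bigl(\tau(d)U^{-1/200}\bigr).
\]
\end{lemma}

We call $d$ \emph{regular} if it has no divisor in $\mathcal E$.

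\begin{proof}
For odd $k$ and $r\le U^{1/100}$, let $\Sigma_k$ be the sum of $\leg\Delta k/x$ over $U\le x<2U$ with $x\equiv a\pmod r$. We will choose $\mathcal E$ so that
\begin{equation}\label{sigmak}
\Sigma_k=\frac{\mu(k)}k\cdot\frac{\log2}r+O(U^{-1/50})
\end{equation}
for all odd squarefree $k\le X$ that are coprime to $r$ and not in $\mathcal E$.

If $k\le U^{7/4}$, complete the sum. The complete sum of $\leg\Delta k$ modulo $k$ is $\mu(k)$, so Weil's bound and partial summation give \eqref{sigmak} with error $O(k^{1/2+\epsilon}/U)$.

Now let $E\ge U^{7/4}$. The function $k\mapsto\leg{\Delta\Delta'}k$, extended by zero to even $k$, is a character modulo $4\Delta\Delta'\ll U^4$. It is nonprincipal unless $\Delta\Delta'$ is a square. In that case $x'$ is the trace of a unit of norm one in $\QQ(\sqrt\Delta)$, which leaves $O(1)$ values of $x'\in[U,2U)$ for each $x$. By Burgess's bound,
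\[
\sum_{\substack{E<k\le2E\\k\text{ odd}}}\Sigma_k^2\ll EU^{-1}+E^{1/2}U^{3/4+\epsilon}\ll EU^{-1/9}.
\]
There are at most $U^{1/50}$ pairs $(r,a)$. Hence only $O(EU^{-1/20})$ integers $k\in(E,2E]$ have $|\Sigma_k|>U^{-1/50}$ for some pair. Let $\mathcal E$ consist of these integers up to $X$, for all $U$ and for $E=2^jU^{7/4}$ with $j\geq0$. Then $\sum_{k\in\mathcal E}1/k\ll U_0^{-1/20}\log X$, and \eqref{sigmak} holds.

To finish, expand
\[
\chi_d^\pm(x)=\prod_{p\mid d}\frac12\left(1+\leg\Delta p\pm1_{p\mid\Delta}\right)=2^{-\omega(d)}\sum_{kg\mid d}(\pm1)^{\omega(g)}\leg\Delta k1_{g\mid\Delta}.
\]
The condition $g\mid\Delta$ places $x$ in $2^{\omega(g)}$ classes modulo $g$. If $g\le U^{1/200}$, apply \eqref{sigmak} with modulus $rg$. If $g$ is larger, then both the sum over $x$ and the corresponding main term are $O(2^{\omega(g)}U^{-1/200})$. Summing over $k$ and $g$ proves the lemma.
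\end{proof}

\subsection{Counting the points that split at the primes dividing $d$}
Fix a cell, a sign $\sg=\pm1$, and $0<\eta<1/5$. Let $\delta>0$ be sufficiently small in terms of $\eta$, and let $Y$ be the power of $2$ in $(X^\delta/2,X^\delta]$. Implied constants may depend on these fixed data and on an arbitrarily small exponent $\epsilon$. The letter $C$ denotes an absolute constant, which may change from line to line. In particular, $C$ does not depend on $\delta$.

For $Y^4\le x<Y^5$ and $\vv=(y,z)$, put
\[
Q_x(\vv)=y^2+\sg xyz+z^2,\qquad f_x(\vv)=Q_x(\vv)+\Delta=F(-\sg x,y,z).
\]
Define $\lambda>1$ by $\lambda+\lambda^{-1}=x$. In the coordinates $\xi=y+\sg z/\lambda$ and $\zeta=z+\sg y/\lambda$, we have $Q_x=\sg\lambda\xi\zeta$.

Choose a smooth function $0\le\phi\le1$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. Choose also a smooth function $0\le\psi\le3$ supported in $[1,2]$ with integral $2$. Write $\Phi(u)=\phi(\sg u/X)$ and $\|\phi\|^2=\int\phi^2$. Set
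\[
W_x(\vv)=\frac{\sqrt\Delta}x\,\Phi(f_x(\vv))\,\psi\!\left(\frac{\log(\zeta/\xi)}{\log Y}\right)
\]
if $\xi,\zeta>0$, and $W_x(\vv)=0$ otherwise. On the support of $W_x$, we have $\xi\zeta\asymp X/x$ and $Y\le\zeta/\xi\le Y^2$, so that $y\sim\xi$ and $z\sim\zeta$. It follows that
\begin{equation}\label{support}
x<y<z<xy/2,\qquad z\ll X^{1/2},\qquad\partial^\alpha W_x\ll_\alpha(Y^4X^{-1/2})^{|\alpha|}.
\end{equation}
Changing variables to $\xi\zeta$ and $\log(\zeta/\xi)$ gives, for any continuous function $g$,
\begin{equation}\label{push}
\int W_x(\vv)g(f_x(\vv))\,d\vv=\frac{\log Y}x\int\Phi(u)g(u)\,du.
\end{equation}

Now let $d\le X^{1/5-\eta}$ be regular, squarefree, and coprime to $N_0$. Put $D=N_0d$ and $T=X/D$. Let $\mathcal P$ be the progression of modulus $D$ given by $n\equiv n_0\pmod{N_0}$ and $d\mid n$. Define
\begin{gather*}
\mathcal X=\{Y^4\le x<Y^5:\ -\sg x\equiv x_0\ (N_0),\ \chi_d^-(x)=1\},\\
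r_x(n)=\sum_{\substack{\vv\in\ZZ^2\cap\mathcal C\\f_x(\vv)=n}}W_x(\vv),\qquad R(n)=\sum_{x\in\mathcal X}r_x(n).
\end{gather*}
For $x\in\mathcal X$, let $\Omega_x$ be the set of $\vv\in\ZZ^2\cap\mathcal C$ with $d\mid f_x(\vv)$. It is periodic modulo $D$ and has density $\kappa\varphi(d)/d^2$, where $\kappa$ is the measure of $\mathcal C$. We put
\[
\nu=\kappa N_0\frac{\varphi(d)}d\log Y,\qquad L=\kappa(\log Y)^2\prod_{p\mid d}\frac{(p-1)(p-3)}{2p^2}\asymp\frac{(\log X)^2}{2^{\omega(d)}}\left(\frac{\varphi(d)}d\right)^4 .
\]
Finally, let $K$ be the least common multiple of the integers up to $w=\frac1{300}\log Y$, so that $Y^{1/400}\le K\le Y^{1/250}$. Let $K_d$ be the largest divisor of $K$ coprime to $D$, and set
\[
\mathfrak s(n)=K_d^{-2}\,\#\{P\in(\ZZ/K_d\ZZ)^3:F(P)\equiv n\}.
\]

\begin{proposition}\label{variance}
Uniformly in $d$,
\[
\sum_{n\in\mathcal P}\bigl(R(n)-L\Phi(n)\mathfrak s(n)\bigr)^2\ll\frac Xd\left(L+\frac{L^2}{\log X\log\log X}\right).
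\]
\end{proposition}

The proof occupies this subsection and the next three. For $(q,6b)=1$, define
\[
G_x(b,q)=q^{-2}\sum_{\vv\bmod q}e_q(bf_x(\vv)),\qquad G(b,q)=\frac1q\sum_{x\bmod q}G_x(b,q),\qquad\mathfrak a(q)=\ssum_{b\bmod q}|G(b,q)|^2.
\]
Then $\mathfrak s(n)=\sum_{q\mid K_d}\sum_b^*G(b,q)e_q(-bn)$. The evaluation of Gauss sums gives
\begin{equation}\label{gauss}
|G_x(b,q)|\le\frac{(\Delta,q)^{1/2}}q,\qquad G_x(b,q)=\leg\Delta q\frac{e_q(b\Delta)}q\quad\text{if }(\Delta,q)=1.
\end{equation}

\begin{lemma}\label{local}
We have
\[
\sum_{\substack{(q,6)=1\\q\nmid K}}\mathfrak a(q)\ll\frac1{\log X\log\log X}.
\]
Moreover, for $0<\beta<1/2$, the proportion of reduced classes $n\bmod K_d$ with $\mathfrak s(n)<\beta$ is $O(1/\log(1/\beta))$, uniformly in $X$ and $d$.
\end{lemma}

\begin{proof}
Let $p\ge5$. We claim that $G(b,p^j)\ll p^{-3j/2}$. For $j=1$, this follows from \eqref{gauss} and Weil's bound. For $j\ge2$, it follows by stationary phase~\cite[\S12.3]{ik}. Indeed, $F$ has five critical points modulo $p$, namely the origin and the points $(\pm2,\pm2,\pm2)$ with $xyz=8$. Their Hessian determinants are $8$ and $-32$, so they are nondegenerate.

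Thus $\mathfrak a(p^j)\ll p^{-2j}$. Since $\mathfrak a$ is multiplicative, the sum in the lemma is $\ll\sum_{p^j>w}p^{-2j}\ll1/(w\log w)$.

Write $\mathfrak s=\prod_{p\mid K_d}\sigma_p$, where $\sigma_p$ is the analogous density modulo $p^j\,\|\,K_d$. Counting only the $x$ with $\leg\Delta p=1$ gives
\[
\sigma_p\ge\frac{p-3}{2p}\cdot\frac{p-1}p\ge\frac4{25}.
\]
Over all classes, $\sigma_p-1$ has mean zero and mean square $\sum_{1\le i\le j}\mathfrak a(p^i)\ll p^{-2}$. Over the reduced classes, it therefore has mean square $O(p^{-2})$ and, by Cauchy--Schwarz on the omitted classes, mean $O(p^{-3/2})$. The factors $\sigma_p$ are independent, and $\log\sigma_p=\sigma_p-1+O((\sigma_p-1)^2)$. Hence $|\log\mathfrak s|$ has bounded mean on the reduced classes, and Markov's inequality applies.
\end{proof}

\subsection{Counting the coincidences between two different conics}
Fix distinct $x,x'\in\mathcal X$, and let $n_1\in\mathcal P\cap[0,D)$. The function $m_x=(f_x-n_1)/D$ takes integer values on $\Omega_x$. For $(b,q)=1$ and $\cc\in\ZZ^2$, put
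\[
S_x(b,q;\cc)=\sum_{\substack{\vv\bmod Dq\\\vv\in\Omega_x}}e_q(bm_x(\vv))\,e_{Dq}(\cc\cdot\vv).
\]
Let $q_0$ denote the largest divisor of $q$ composed of primes dividing $D\Delta\Delta'$.

\begin{lemma}\label{expsum}
For $q\le X$ and every integer $u$,
\[
\ssum_{b\bmod q}e_q(u\bar b)\,S_x(b,q;\cc)\overline{S_{x'}(b,q;\cc')}\ll Y^Cq^{5/2}q_0^{1/2}\,d\,(\cc,d)^{1/2}(\cc',d)^{1/2}.
\]
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, the sum is a product of local sums $\Pi_p$ of the same shape, with the parameters multiplied by units. Let $p^i\,\|\,D$ and $p^j\,\|\,q$. The local version of $S_x$ is
\[
s(b)=\sum_{\vv\bmod p^{i+j}}e_{p^{i+j}}\bigl(b(f_x(\vv)-n_1)+\cc\cdot\vv\bigr),
\]
where $\vv$ is subject to the conditions modulo $p^i$ that define $\Omega_x$.

\emph{Case 1}. Suppose that $p\nmid D\Delta\Delta'$. Completing the square gives
\[
s(b)=\leg\Delta{p^j}p^j\,e_{p^j}\bigl(b(\Delta-n_1)+k\bar b\bigr)
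\]
with $k$ independent of $b$. Thus $\Pi_p$ is $\pm p^{2j}$ times a Kloosterman sum with first argument $\Delta-\Delta'$, and
\[
|\Pi_p|\le(j+1)p^{5j/2}(\Delta-\Delta',p^j)^{1/2}.
\]

\emph{Case 2}. Suppose that $p\mid N_0\Delta\Delta'$. On each class modulo $p^i$, the sum $s(b)$ is a Gauss sum modulo $p^j$ with quadratic part $bp^iQ_x$. The Hessian of this form has determinant $-b^2p^{2i}\Delta$, so squaring bounds the Gauss sum by $p^{i+j}|\Delta|_p^{-1/2}$. There are at most $p^{2i}$ classes. Hence $|\Pi_p|\le p^{6i+3j}|\Delta\Delta'|_p^{-1/2}$.

\emph{Case 3}. Suppose that $p\mid d$, so that $i=1$. Change variables over $\ZZ_p$ so that $Q_x=v_1v_2$. If $j=0$, then $s$ is a Kloosterman sum over $v_1v_2\equiv-\Delta\pmod p$, and
\[
|\Pi_p|\le4p\,(\cc,p)^{1/2}(\cc',p)^{1/2}.
\]
If $j\ge1$, write $v_2=\bar v_1(pk-\Delta)$ and sum over $k\bmod p^j$. This gives
\[
|s(b)|=p^j\Bigg|\ssum_{\substack{v_1\bmod p^{j+1}\\bv_1\equiv-c_2\ (p^j)}}e_{p^{j+1}}(c_1v_1-\Delta c_2\bar v_1)\Bigg|\le p^{j+1}.
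\]
The remaining sum is empty if $p\mid c_2$. Otherwise, its phase is linear along the $p$ values of $v_1$, and it vanishes unless $\Delta b^2\equiv-c_1c_2\pmod p$. At most $2p^{j-1}$ values of $b$ survive, so $|\Pi_p|\le2p^{3j+1}$.

Multiplying these bounds proves the lemma, because $0<|\Delta-\Delta'|\le Y^{10}$, $\Delta\Delta'\le Y^{20}$, and $\tau(q)4^{\omega(d)}\ll Y$.
\end{proof}

\begin{lemma}\label{offdiag}
We have
\[
\sum_{n\in\mathcal P}r_x(n)r_{x'}(n)=T\|\phi\|^2\frac{\nu^2}{xx'}\sum_{(q,D)=1}\ \ssum_{b\bmod q}G_x(b,q)\overline{G_{x'}(b,q)}+O(Y^CdT^{3/4}).
\]
\end{lemma}

\begin{proof}
The left side is $\int_0^1\mathcal S_x(\alpha)\overline{\mathcal S_{x'}(\alpha)}\,d\alpha$, where $\mathcal S_x(\alpha)=\sum_{\vv\in\Omega_x}W_x(\vv)e(\alpha m_x(\vv))$. Use the Farey dissection of order $H=\lfloor T^{1/2}\rfloor$. The neighbors of $b/q$ have denominators in $(H-q,H]$ congruent to $\pm\bar b$ modulo $q$. Hence, for fixed $q$ and $\theta$, the point $b/q+\theta$ lies on the arc of $b/q$ exactly when $\bar b$ belongs to a certain interval modulo $q$. This interval is complete for $|\theta|<1/(2qH)$ and empty for $|\theta|>1/(qH)$. By Fourier expansion, the bound of Lemma~\ref{expsum} also holds for the sum over $\bar b$ in any interval, after increasing $C$.

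Poisson summation gives
\begin{gather*}
\mathcal S_x(b/q+\theta)=(Dq)^{-2}\sum_{\cc\in\ZZ^2}S_x(b,q;\cc)J_x(\theta,\cc),\\
J_x(\theta,\cc)=\int W_x(\vv)\,e\!\left(\theta m_x(\vv)-\frac{\cc\cdot\vv}{Dq}\right)d\vv .
\end{gather*}
Put $\Theta=1+|\theta|T$, so that $\Theta\ll H/q$ on the arcs. By \eqref{support} and integration by parts, the terms with
\[
|\cc|>Z:=Y^6Dq\Theta X^{-1/2}
\]
contribute less than any fixed negative power of $X$. For all $\cc$, we have $J_x\ll Y^8X/\Theta$. For $|\theta|T\le1$, this is the trivial bound. Otherwise it follows from Parseval's formula, since the Fourier transform of $e(\theta Q_x/D)$ has constant modulus $D/(|\theta|\sqrt\Delta)$, while $\|\widehat W_x\|_1\ll Y^8$ by \eqref{support}.

We will also use the bound $\sum_{k\mid(D\Delta\Delta')^\infty}k^{-1/2}\ll X^\epsilon$. It implies, for $B\ge1$, that
\begin{equation}\label{qsums}
\sum_{q\le B}q^{-1/2}q_0^{1/2}\ll X^\epsilon B^{1/2},\qquad\sum_{q>B}q^{-3/2}q_0^{1/2}\ll X^\epsilon B^{-1/2}.
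\end{equation}

The sum of $(\cc,d)^{1/2}(\cc',d)^{1/2}$ over $(\cc,\cc')\ne(0,0)$ with $|\cc|,|\cc'|\le Z$ is $\ll\tau(d)^2(Z^4+d^{1/2}Z^2)$. The nonzero frequencies therefore contribute
\begin{align*}
&\ll Y^Cd\sum_{q\le H}q^{5/2}q_0^{1/2}\int_{|\theta|\le1/(qH)}\frac{X^2(Z^4+d^{1/2}Z^2)}{(Dq)^4\Theta^2}\,d\theta\\
&\ll Y^Cd\sum_{q\le H}\frac{q^{5/2}q_0^{1/2}}{qH}\left(\frac{H^2}{q^2}+\frac{d^{1/2}X}{D^2q^2}\right)\ll Y^CdH^{3/2}.
\end{align*}

It remains to treat $\cc=\cc'=0$. By Lemma~\ref{expsum} and \eqref{qsums}, the moduli $q>H/Y$ contribute $O(Y^CT^{3/4})$. By \eqref{push},
\[
J_x(\theta,0)=\frac{\log Y}x\int\Phi(u)\,e\bigl(\theta(u-n_1)/D\bigr)\,du,
\]
which decays faster than any power of $\Theta$. For $q\le H/Y$, we may thus take the complete sum over $b$ and integrate over all real $\theta$, with negligible error. Plancherel's formula evaluates the integral of $J_x\overline{J_{x'}}$ as $DX\|\phi\|^2(\log Y)^2/(xx')$.

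If $q$ shares a prime with $D$, then $S_x(b,q;0)=0$, by Lemma~\ref{cell}(2) or by Case 3 above. Otherwise,
\[
(Dq)^{-2}S_x(b,q;0)=\kappa\frac{\varphi(d)}{d^2}\,e_q(-b\bar Dn_1)\,G_x(b\bar D,q).
\]
We obtain the stated main term, truncated at $q\le H/Y$. Extending it to all $q$ costs $O(Y^CT^{3/4})$ by \eqref{qsums}, since the bound of Lemma~\ref{expsum} holds for every $q$ with an additional factor $\tau(q)$, and $\tau(q)\ll q^\epsilon$.
\end{proof}

\subsection{A single conic rarely contributes two points to the same surface}

\begin{lemma}\label{diag}
For $x\in\mathcal X$, we have $\sum_{n\in\mathcal P}r_x(n)^2\ll T(\nu+Y^{-1})/x$.
\end{lemma}

\begin{proof}
Expand the square as a sum over pairs $\vv,\vv'$. By Poisson summation and \eqref{push}, the pairs with $\vv=\vv'$ contribute $O(T\nu/x)$. We must count the pairs $\vv\ne\vv'$ in the support of $W_x$ with
\[
Q_x(\vv)=Q_x(\vv')\equiv-\Delta\pmod d.
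\]
Their $(\xi,\zeta)$-coordinates have the form $(\xi,\zeta)$ and $(\rho\xi,\zeta/\rho)$, where $\rho\ne1$ and $Y^{-1/2}\le\rho\le Y^{1/2}$.

The integral map $J(y,z)=(xy+2\sg z,\,-2\sg y-xz)$ multiplies $\xi$ by $\sqrt\Delta$ and $\zeta$ by $-\sqrt\Delta$. Write $\vv-\vv'=g\uu$ with $g\ge1$ and $\uu=(u_1,u_2)$ primitive. Let $k$ be the greatest common divisor of the entries of $J\uu$. Since $J^2=\Delta$, we have $k\mid\Delta$. Taking linear combinations of the two entries also shows that
\[
k\mid2Q_x(\uu),\qquad k\mid2(u_2^2-u_1^2).
\]
Comparing coordinates, we find that
\[
\vv+\vv'=\frac{g'}kJ\uu,\qquad\text{where}\quad g'=\frac{1+\rho}{1-\rho}\cdot\frac{gk}{\sqrt\Delta}\in\ZZ\setminus\{0\}.
\]
The pair $\vv,\vv'$ is thus determined by $(\uu,g,g')$, and
\[
8Q_x(\vv)=ab,\qquad a:=\frac\Delta kg'^2-kg^2\in\ZZ,\qquad b:=-\frac{2Q_x(\uu)}k\in\ZZ.
\]
Fix $k$ and dyadic sizes $|a|\asymp A$, $|b|\asymp B$, with $AB\asymp X$. There are $O(X^\epsilon)$ choices for these.

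Since $a=(\Delta g'^2/k)\cdot4\rho/(1+\rho)^2$, both $\Delta g'^2/k$ and $kg^2$ are at most $Y^{1/2}a$. Hence $g\ll(Y^{1/2}A/k)^{1/2}$ and $|g'|\ll(Y^{1/2}Ak/\Delta)^{1/2}$. This leaves $O(Y^{1/2}A/x)$ pairs $(g,g')$.

The ratio of the $\zeta$- and $\xi$-coordinates of $\uu$ has absolute value $\zeta/(\rho\xi)$. This is the geometric mean of the ratios for $\vv$ and $\vv'$, so it lies in $[Y,Y^2]$. It follows that $|Q_x(\uu)|\gg xu_2^2/Y^2$ and
\[
|u_1|<|u_2|\ll E:=(Y^2kB/x)^{1/2}.
\]
As $2(u_2^2-u_1^2)$ is a nonzero multiple of $k$, the divisor bound leaves $O(X^\epsilon E^2/k)=O(X^\epsilon Y^2B/x)$ vectors $\uu$.

We now use the congruence $ab\equiv-8\Delta\pmod d$, in which both sides are units.

\emph{Case 1}. Suppose that $A\ge B$. The range for $g$ has length $\gg X^{1/4}Y^{-5}\ge d$. Given $\uu$ and $g'$, the congruence restricts $g$ to at most $\tau(d)$ classes modulo $d$. This saves a factor $d/\tau(d)$.

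\emph{Case 2}. Suppose that $A<B$. Then $E\gg X^{1/4}Y^{-2}\ge kd$. Given $g$, $g'$, and $u_2$, the congruence and the condition $k\mid2\sg u_1+xu_2$ restrict $u_1$ to at most $2\tau(d)$ classes modulo $kd$. There are therefore $O(\tau(d)E^2/(kd))$ vectors $\uu$ for each $(g,g')$, and we again save $d/\tau(d)$.

In total there are $\ll X^{1+\epsilon}Y^{5/2}/(dx^2)$ pairs. Since $x\ge Y^4$, this is $O(T/(xY))$.
\end{proof}

\subsection{Evaluating the variance}

\begin{proof}[Proof of Proposition~\ref{variance}]
For $q\le K$ coprime to $D$, apply Lemma~\ref{chars} with $r=N_0q$ to each dyadic interval in $[Y^4,Y^5)$. This gives
\begin{equation}\label{xsum}
\nu\sum_{x\in\mathcal X}\frac{G_x(b,q)}x=LG(b,q)+O(qX^\epsilon Y^{-1/50}).
\end{equation}
Summed over all $b$ and all $q\le K$, the error is $O(K^3X^\epsilon Y^{-1/50})=O(Y^{-1/200})$. Below, we put $c=1/2000$ and $\mathfrak A=\sum_{q\mid K_d}\mathfrak a(q)$.

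Since $DK\le X^{1/4}$, only the zero frequency matters when Poisson summation is applied in $n$, or in $\vv$, to the following two sums. Using \eqref{push} and \eqref{xsum}, we obtain
\begin{align}
\sum_{n\in\mathcal P}\bigl(L\Phi(n)\mathfrak s(n)\bigr)^2&=T\|\phi\|^2L^2\mathfrak A+O(TY^{-c}),\label{m1}\\
\sum_{n\in\mathcal P}R(n)L\Phi(n)\mathfrak s(n)&=T\|\phi\|^2L^2\mathfrak A+O(TY^{-c}).\label{m2}
\end{align}

We turn to $\sum R(n)^2$. By Lemma~\ref{diag} and the case $q=1$ of \eqref{xsum}, the terms with $x=x'$ contribute $O(TL+TY^{-c})$. For $x\ne x'$, we use Lemma~\ref{offdiag}. Its error terms total $O(Y^CdT^{3/4})$. This is $O(T/Y)$ for small $\delta$, because $dT^{-1/4}\ll X^{-5\eta/4}$.

Next, we truncate the series in Lemma~\ref{offdiag} at $q\le K$. Its terms $\mathfrak t(q)=\sum_b^*G_x\overline{G_{x'}}$ are multiplicative in $q$. By \eqref{gauss}, we have $|\mathfrak t(q)|\le q^{-2}$ when $q$ is coprime to $\Delta\Delta'(\Delta-\Delta')$. For all $q$, we have
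\[
|\mathfrak t(q)|\le q^{-1}(\Delta,q)^{1/2}(\Delta',q)^{1/2}\le q^{-1/2}(\Delta,\Delta')^{1/2}.
\]
Consequently,
\[
\sum_{q>K}|\mathfrak t(q)|\le K^{-1/4}\sum_qq^{1/4}|\mathfrak t(q)|\ll X^\epsilon K^{-1/4}(\Delta,\Delta')^{1/2}.
\]
For $g\mid\Delta$, the integers $x'$ with $g\mid\Delta'$ exceed $g^{1/2}$ and lie in $O(X^\epsilon)$ classes modulo $g$. The sum of their reciprocals is thus $O(X^\epsilon g^{-1/2})$. Hence $\sum_{x,x'}(\Delta,\Delta')^{1/2}/(xx')\ll X^\epsilon$, and the truncation costs $O(TY^{-c})$ in total.

After truncating, we may restore the terms $x=x'$ in the main term at a cost of $O(TY^{-3})$. The sum over $x$ and $x'$ is now the squared modulus of the left side of \eqref{xsum}. We conclude that
\[
\sum_{n\in\mathcal P}R(n)^2=T\|\phi\|^2L^2\sum_{\substack{q\le K\\(q,D)=1}}\mathfrak a(q)+O(TL+TY^{-c}).
\]
Combine this with \eqref{m1}, \eqref{m2}, and Lemma~\ref{local}. Since $L\gg X^{-\epsilon}$, the term $TY^{-c}$ is absorbed by $TL$, and the proposition follows.
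\end{proof}

\subsection{Reciprocity accounts for the last prime}

\begin{lemma}\label{key}
Fix a cell, $\sg$, $\eta$, an integer $s\ge1$, and $\eps'>0$. There is $\beta>0$ such that the following holds for large $X$. Let $d$ be as in Proposition~\ref{variance}. Assume that $\omega(d)\le1.1\log\log X$ and that each prime factor of $s$ divides $D$. Consider the integers
\[
n=\sg sd\ell\equiv n_0\pmod{N_0},\qquad X\le|n|\le2X,\qquad\ell\text{ prime}.
\]
For all but at most $\eps'X/(d\log X)$ of them, the surface $F=n$ contains at least $\beta L$ points $(-\sg x,y,z)$ with $3\le x<y<z<xy/2$ that are trace triples of pairs in $\Gamma(N)$.
\end{lemma}

\begin{proof}
Take a point counted by $R(n)$. It splits at the primes of $\Sigma$ by Lemma~\ref{cell}, and at all other primes except possibly $\ell$ by (S1). By (S3) and Lemma~\ref{lift}, it is the trace triple of a pair in $\Gamma(N)$. It satisfies the required inequalities by \eqref{support}. Since $W_x\le3$, it suffices to show that $R(n)\ge3\beta L$.

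The map $\ell\mapsto n$ permutes the reduced classes modulo $K_d$. By the Brun--Titchmarsh inequality, each such class contains $O(X/(d\varphi(K_d)\log X))$ of our primes $\ell$. By Lemma~\ref{local}, we can therefore choose $\beta$ so that $\mathfrak s(n)\ge6\beta$ with at most $\frac12\eps'X/(d\log X)$ exceptions.

The bound on $\omega(d)$ gives $L\ge(\log X)^{1.2}$. By Proposition~\ref{variance}, the number of $n\in\mathcal P$ with $|R(n)-L\Phi(n)\mathfrak s(n)|>3\beta L$ is
\[
\ll\frac X{\beta^2d}\left(\frac1L+\frac1{\log X\log\log X}\right)=o\left(\frac X{d\log X}\right).
\]
As $\Phi(n)=1$ in our range, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\eps>0$. Consider the $n=t-2$ with $X\le\sg n\le2X$ such that $t$ is admissible and $n$ has a prime factor $\ell>|t|^{4/5}$. Write $n=\sg sd\ell$, where $d$ is the product of the primes outside $\Sigma$ that divide $n/\ell$. Choose $\eta$ small and $s_0$ large in terms of $\eps$ and $N$. After discarding $O(\eps X)$ integers, we may assume the following.
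\begin{itemize}
\item The integer $n$ lies in the ball of one of finitely many cells, chosen in terms of $\eps$.
\item We have $d\le X^{1/5-\eta}$. Indeed, by Mertens' theorem, only $O(\eta X)$ integers up to $2X$ have a prime factor between $\frac12X^{4/5}$ and $2X^{4/5+\eta}$.
\item We have $s\le s_0$. Indeed, $s$ is at most $6N$ times the squarefull part of $n$.
\item The integer $d$ is regular, $\omega(n)\le1.1\log\log X$, and $\varphi(d)/d\ge\eps$. These follow from Lemma~\ref{chars}, the Hardy--Ramanujan theorem, and the bounded mean of $|n|/\varphi(|n|)$, respectively.
\end{itemize}
Apply Lemma~\ref{key} to each cell and each $s\le s_0$. Since $\sum_{d\le X}1/d\ll\log X$, the exceptions number at most $\eps X$ when $\eps'$ is small enough. For every remaining $n$, the lemma supplies
\begin{equation}\label{lower}
\gg_{\eps,N}2^{-\omega(n)}(\log X)^2
\end{equation}
points on $M_t$ that come from pairs in $\Gamma(N)$. Summing over dyadic ranges and letting $\eps\to0$ proves the first assertion.

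In any fixed residue class, the integers $n$ with a prime factor greater than $|n+2|^{4/5}$ have relative density $\log(5/4)$. This follows by counting the multiples of each such prime and applying Mertens' theorem. The second assertion follows.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{sec:thm2}

\subsection{Counting orbits by their smallest points}
We use a form of the reduction theory of~\cite[Theorem 1.1]{gs}. We include the proof because we need it for all $t\neq2$. Call a point \emph{reduced} if $3\le|x|\le y\le z$ and either $x<0$ or $2z<xy$.

\begin{lemma}\label{reduce}
Distinct reduced points lie in distinct orbits. Moreover, for each power of two $U\in[2,X]$, there is a family $\mathcal R_U$ of rectangles with the following properties.
\begin{enumerate}
\item The rectangles of $\mathcal R_U$ have both sides $\gg\max(U,X^{1/5})$, and their total area is $O(XU^{-1}\log U)$.
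\item With $O(X)$ exceptions, each orbit with $0<|F|\le2X$ contains a point such that $|x|\ge3$ and, for some $U$, we have $U\le|x|<2U$ and $(y,z)$ lies in a rectangle of $\mathcal R_U$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this paragraph, coordinates are compared by absolute value. At a reduced point, each Vieta involution increases the coordinate it changes and makes that coordinate the strict maximum. If all coordinates are at least $3$ and one is the strict maximum, the same is true of the involutions in the other two coordinates. By induction, a nonempty reduced word in the involutions sends a reduced point to a point where one involution decreases a coordinate. Such a point is not a signed permutation of a reduced point. The signed permutations in the Markoff group normalize the set of Vieta involutions, and they cannot interchange two reduced points. This proves the first assertion.

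In a given orbit with $0<|F|\le2X$, choose a point minimizing $|x|+|y|+|z|$, with $|x|\le y\le z$. If $x\le0$, then $F+4=x^2+y^2+z^2+|x|yz$, so $z\ll X^{1/2}$ and $|x|yz\ll X$. If $x>0$, minimality gives $2z\le xy$. This forces $x\ge3$, since $x=2$ would give $y=z$ and $F=0$. It then gives $-F\ge xyz/6-x^2$, and hence $xyz\ll X$.

The points with $|x|\le2$ number $O(X)$, and those with $y<X^{1/5}$ number $O(X^{9/10})$. These are our exceptions. Every other point has $U\le|x|<2U$ and $V\le y<2V$ for powers of two with
\[
\max(U,X^{1/5})\ll V\ll(X/U)^{1/2},\qquad V\le z\ll\min\left(\frac X{UV},\ \max(UV,X^{1/2})\right).
\]
For each $V$ that occurs, take the rectangle given by $V\le y<2V$ and this upper bound for $z\geq0$. The rectangles with $UV<X^{1/2}$ have total area $O(X/U)$. There are $O(\log U)$ others, each of area $O(X/U)$.
\end{proof}

\subsection{The lower bounds}
The points supplied by Lemma~\ref{key} are reduced. Thus \eqref{lower}, with $N=1$, is the lower bound in Theorem~\ref{thm2}(2).

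For part (1), apply Lemma~\ref{key} with $N=s=\sg=1$, with $\eta=1/10$, and with a cell having $n_0=1$. For each $d\le X^{1/10}$ coprime to $6$, there are $\gg X/(d\log X)$ primes $\ell\in[X/d,2X/d]$ with $d\ell\equiv1\pmod{N_0}$. Choose $\eps'$ so that at most half of them are exceptional. Distinct pairs $(d,\ell)$ give distinct integers $n$, so
\[
\sum_{X\le n\le2X}\hc(n+2)\gg X\log X\sum_d\frac1d\prod_{p\mid d}\frac{(p-1)(p-3)}{2p^2}.
\]
Here $d\le X^{1/10}$ runs over the regular squarefree integers coprime to $6$ with $\omega(d)\le1.1\log\log X$.

Without the conditions of regularity and on $\omega(d)$, the sum over $d$ is $\asymp(\log X)^{1/2}$ by Mertens' theorem. The irregular $d$ contribute $O(U_0^{-1/30}\log X)=o(1)$. Those with $\omega(d)>1.1\log\log X$ contribute $O((\log X)^{1-1.1\log2})=O((\log X)^{1/4})$. This proves the lower bound in part (1).

\subsection{The upper bounds}
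For a prime $p\ge5$ and a fixed $x$, the congruence $F\equiv0\pmod p$ has exactly $p-\leg\Delta p$ solutions $(y,z)$. If $p\nmid\Delta$, these are all smooth. It follows that the classes $P\bmod p^2$ with $\leg\Delta p=-1$ and $p\,\|\,F(P)$ have density
\[
\frac{p-1}{2p}\cdot\frac{p+1}{p^2}\cdot\frac{p-1}p=\frac1{2p}+O(p^{-2}).
\]
By (S2), a commutator point with $|x|\geq3$ avoids these classes.

Each box in Lemma~\ref{reduce} has all three sides $\gg U$. Selberg's upper bound sieve~\cite[Chapter 6]{ik}, with the primes $5\le p\le U^{1/100}$, shows that the number of commutator points in the box is $O((\log U)^{-1/2})$ times its volume. The boxes for a given $U$ have total volume $O(X\log U)$. Therefore,
\[
\sum_{3\le|t|\le X}\hc(t)\ll X+\sum_UX(\log U)^{1/2}\ll X(\log X)^{3/2},
\]
which completes the proof of part (1).

For the upper bound in part (2), let $X\le|n|\le2X$, and let $0<\gamma\le1/100$ be small in terms of $\eps$. Write $|n|=sdm$, where $d$ is the product of the primes $5\le p\le X^\gamma$ with $p\,\|\,n$, and $m$ is the part of $n$ composed of primes greater than $X^\gamma$. The mean of $\log d$ is $O(\gamma\log X)$. Arguing as in the proof of Theorem~\ref{thm1}, we may discard $O(\eps X)$ integers and assume that
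\[
d\le X^{1/100},\qquad s\le s_0,\qquad d\text{ is regular},\qquad\omega(n)\le1.1\log\log X,\qquad\varphi(d)/d\ge\eps .
\]
Then $\omega(n)=\omega(d)+O_\eps(1)$. We also discard the $O(X/\log X)$ integers $n$ that carry more than $\log X$ of the exceptional orbits in Lemma~\ref{reduce}. For the remaining $n$, the exceptional orbits are harmless, because $\log X\le2^{-\omega(n)}(\log X)^2$. Let $h'(n)$ be the number of other orbits of commutator points.

Fix $s$ and $d$. A point counted by $h'(n)$ has $\chi_d^+(|x|)=1$ by (S2). It also has $d\mid F$, and $p\nmid F$ for every $p\le X^\gamma$ not dividing $sd$. Fix $x$ and a rectangle in $\mathcal R_U$. The pair $(y,z)$ lies in at most $d$ classes modulo $d$, and both sides of the rectangle are $\gg X^{1/5}$. By Selberg's sieve, the number of such pairs is at most a constant times the area of the rectangle times
\[
\frac1d\prod_{\substack{5\le p\le X^\gamma\\p\nmid sd}}\left(1-\frac{p-1}{p^2}\right)\ll_\eps\frac1{d\log X}.
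\]
Now sum over the rectangles and over $x$. We use the trivial bound for $U<U_0$ and Lemma~\ref{chars} for $U\ge U_0$. The sum of $h'(n)$ over the remaining $n$ with the given $s$ and $d$ is then
\begin{align*}
&\ll_\eps\frac X{d\log X}\sum_U\log U\sum_{U\le x<2U}\frac{\chi_d^+(x)}x\\
&\ll\frac X{d\log X}\Bigg(\log X+(\log X)^2\prod_{p\mid d}\frac{p+1}{2p}\Bigg)\ll_\eps\frac{X\log X}{2^{\omega(d)}d}.
\end{align*}
Summing over $s$ and $d$ gives $\sum2^{\omega(n)}h'(n)\ll_\eps X(\log X)^2$, where the sum is over all remaining $n$. By Markov's inequality, $h'(n)\ll_\eps2^{-\omega(n)}(\log X)^2$ with at most $\eps X$ further exceptions. Summing over dyadic ranges and rescaling $\eps$ completes the proof of Theorem~\ref{thm2}.\qed

\section{Concluding Remarks}\label{sec:conclusion}

We expect that almost every admissible integer is the trace of a commutator, and that the lower bound in Theorem~\ref{thm2}(2) holds without any condition on the prime factors of $t-2$. The exponent $4/5$ reflects the range $d\le X^{1/5-\eta}$ in which Lemma~\ref{offdiag} saves a power of $X$. Spectral estimates for sums of Kloosterman sums may enlarge this range. When $t-2$ has several large prime factors, reciprocity pairs the splitting condition at a divisor with the condition at the complementary divisor. Our approach would then require moduli up to nearly $X^{1/2}$. That problem is of the same kind as the triple correlation of the divisor function.

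A second direction is to find the leading constant in Sarnak's question. We expect that
\[
\sum_{3\le|t|\le X}\hc(t)\sim cX(\log X)^{3/2}
\]
for some $c>0$. A positive proportion of the orbits have smallest coordinate larger than $X^\delta$. A proof would have to control the large prime factors of $F$ on these orbits, which our method does not do.

Finally, one can ask whether the commutators in every finite-index subgroup of $\SL_2(\ZZ)$ have a positive proportion of the integers as traces. Lemma~\ref{lift} detects membership in $\Gamma(N)$ by congruences on the trace triple, and we know of no substitute for noncongruence subgroups.

\end{document}
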